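\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{context}[thm]{Context}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bG}{\mathbb G}
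\newcommand{\bK}{\mathbb K}\newcommand{\bP}{\mathbb P}\newcommand{\bT}{\mathbb T}
\newcommand{\bV}{\mathbb V}\newcommand{\bZ}{\mathbb Z}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSO}{PSO}\DeclareMathOperator{\SO}{SO}

\begin{document}
\title{S-duality for the moduli of gauged maps from a smooth curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kapustin proposed an analogue of geometric Langlands duality in which Higgs bundles are replaced by gauged maps. Its basic case comes from the S-duality of $SU(2)$ gauge theory with four flavors. We construct the corresponding equivalences of categories on every smooth projective complex curve of genus at least two. The geometric statement is a derived equivalence between the moduli of $\SL_2$-gauged maps attached to a general rank four bundle and to its dual, in large degree. We deduce that for every $\PSO_8$-bundle on the curve, any two of the three vortex moduli problems related by triality have Landau--Ginzburg models with equivalent categories of matrix factorizations. This gives pairs of derived equivalent noncommutative Calabi--Yau double covers of the moduli space of rank two bundles. Our proof uses $\Theta$-stratifications to extend a flop of Quot schemes across the vertex of a cone.
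\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The classical limit of the geometric Langlands correspondence asserts that the moduli of Higgs bundles for Langlands dual groups have equivalent derived categories \cite{DP}. Kapustin and Witten traced this to the S-duality of $\mathcal N=4$ gauge theory \cite{KW}. A Higgs bundle is a twisted gauged map whose target is the adjoint representation, and Kapustin argued that the duality persists for the other targets that come from superconformal $\mathcal N=2$ theories \cite{Ka}. His main example is the Seiberg--Witten theory, with gauge group $SU(2)$ and four flavors. Its duality group acts on the flavor group $\mathrm{Spin}(8)$ through triality \cite{SW}. In the presence of a flavor bundle, one therefore expects derived equivalences between three different moduli spaces.

Halpern-Leistner and Fernandez Herrero developed Harder--Narasimhan theory for gauged maps and used it to compute indices of tautological complexes \cite{HLH}. In this paper we use stratifications of the same kind to control the whole derived category, and we construct these equivalences.

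Fix a smooth projective complex curve $C$ of genus $g\geq2$, with canonical bundle $K$. Let $U$ be a vector bundle of rank $4$ and $\xi$ a line bundle on $C$. A \emph{gauged map} is a pair $(F,\psi)$, where $F$ is a rank $2$ bundle with $\det F\cong\xi$ and $\psi:U\to F$. It is \emph{semistable}, in the sense of Mundet, if $\psi$ does not factor through a line subbundle of degree greater than $\frac12\deg\xi$. We denote the stack of semistable gauged maps by $\cM=\cM(U,\xi)$, and we set
\[
\chi:=\chi(C,U^\vee\otimes F)=4\deg\xi-2\deg U+8(1-g),\qquad \eta:=\tfrac12\chi+2g-2.
\]
We do not fix the isomorphism $\det F\cong\xi$. Thus $\cM$ is the quotient by the scaling action of $\bG_m$ of a stack of twisted maps $C\to\Hom(\bC^4,\bC^2)/\SL_2$, and the universal determinant is $\xi\boxtimes\cO(1)$ for a line bundle $\cO(1)$. The generalized Hitchin morphism is
\[
b=\wedge^2\psi:\cM\to\bA/\bG_m,\qquad \bA:=H^0(C,\wedge^2U^\vee\otimes\xi).
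\]

When $\deg\xi$ is even there are strictly semistable points, and we use a window subcategory in the sense of \cite{SVdB,HLS,PT}.

\begin{defn}
$\cW=\cW(U,\xi)\subset\Perf(\cM)$ is the full subcategory of complexes whose $\bG_m^2$-weights $(w_1,w_2)$ satisfy $|w_1-w_2|<\eta/2$ at every point $(L_1\oplus L_2,0)$ with $\deg L_1=\deg L_2$. If $\deg\xi$ is odd, then $\cW=\Perf(\cM)$.
\end{defn}

\subsubsection*{The duality}
The \emph{dual data} are $U^\sharp:=U^\vee$ and $\xi^\sharp:=\xi\otimes\det U^{-1}$. They have the same $\chi$ and the same Hitchin base $\bA$. We decorate everything attached to them with $\sharp$. Recall that $U$ is \emph{very stable} if it has no nonzero nilpotent Higgs field. Very stable bundles are stable, and they form a dense open set \cite{La}.

\begin{thm}[cf.\ Section \ref{S:equivalence}]\label{T:main}
There is a constant $\chi_0$, depending only on $C$, with the following property. If $U$ is very stable and $\chi\geq\chi_0$, then $\cM$ and $\cM^\sharp$ are smooth, and there is a $\Perf(\bA/\bG_m)$-linear equivalence
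\[
\Phi:\cW(U^\sharp,\xi^\sharp)\xrightarrow{\ \sim\ }\cW(U,\xi).
\]
It takes $\cO$ to $\cO$, and $F^\sharp_x$ to $\cone(F_x^\vee\to U_x^\vee)$ for each $x\in C$.
\end{thm}

The two stacks are birational, but they are very different over $0\in\bA$, where they contain the moduli of semistable bundles with determinants $\xi$ and $\xi^\sharp$. If $\deg U$ is odd, then one of these moduli spaces has odd degree and the other has even degree.

\subsection{Triality}

Let $S$ be a rank $8$ bundle with a nondegenerate quadratic form valued in $K\otimes\xi^{-1}$. A \emph{vortex} for $S$ is a pair $(F,Q)$, with $F$ as above and $Q\in H^0(C,F\otimes S)$, such that $Q:F^\vee\to S$ has isotropic image. This condition is the vanishing of the complex moment map. The vortex is \emph{semistable} if $Q$ does not lie in $L\otimes S$ for a line subbundle $L\subset F$ of degree greater than $\frac12\deg\xi$. The case $\xi=\cO$ and $S=\cO^4\oplus K^4$ is the one considered in \cite{Ka}.

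A $\PSO_8$-bundle determines three such bundles $S$, one for each outer node of the Dynkin diagram. Each is well defined up to twisting by a line bundle, which does not change the moduli of vortices.

A linear form $e\in\bA^\vee$ gives a potential $e\circ b$ on $\cM$, and hence a category $\MF(U,\xi,e)$ of graded matrix factorizations in $\cW$ (Definition \ref{D:MF}). Although Theorem \ref{T:main} concerns general bundles of large degree, these potentials allow us to reach every flavor bundle.

\begin{thm}[cf.\ Section \ref{S:triality}]\label{T:triality}
Let $P$ be any $\PSO_8$-bundle on $C$, and let $S$ and $S^\sharp$ be two of its three orthogonal bundles. There are data $(U,\xi,e)$, with $U$ very stable and $\chi$ arbitrarily large, such that:
\begin{enumerate}
\item the critical points of $e\circ b$ on $\cM$ and on $\cM^\sharp$ are the semistable vortices for $S$ and for $S^\sharp$ respectively; and
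\item there is an equivalence $\MF(U,\xi,e)\simeq\MF(U^\sharp,\xi^\sharp,e)$.
\end{enumerate}
\end{thm}

When $\deg\xi$ is odd, we also show that $\MF(U,\xi,e)$ depends only on $S$ (Proposition \ref{P:independence}). For a general flavor bundle the theorem becomes a statement about the moduli space $N$ of stable rank $2$ bundles with fixed determinant of odd degree.

\begin{cor}\label{C:covers}
Let $P$ be a very stable $\SO_8$-bundle with $w_2(P)\neq0$, and let $S^\pm$ be its two half-spin bundles. Let $X^\pm\to N$ be the double covers branched along the theta divisors $\{F\mid H^0(F\otimes S^\pm)\neq0\}\in|-2K_N|$. There are sheaves of even Clifford algebras $\mathcal{C}l^\pm$ on $X^\pm$, Azumaya where $h^0(F\otimes S^\pm)\leq1$, such that $\Perf(X^+,\mathcal{C}l^+)\simeq\Perf(X^-,\mathcal{C}l^-)$.
\end{cor}

\subsection{Extending a flop across the vertex}

The open substacks $\cQ\subset\cM$ and $\cQ^\sharp\subset\cM^\sharp$ where $b\neq0$ are Quot schemes, and they differ by a flop. The difficulty lies over $0\in\bA$, where we know no variation of stability that relates $\cM$ to $\cM^\sharp$. The proof has three stages.

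\subsubsection*{Stage 1} In Section \ref{S:generators} we generate $\cW$ by explicit complexes. They are exterior powers of Atiyah--Bott complexes, of degree at most about $\chi/4$, together with a much smaller family twisted by the determinant of cohomology.

\subsubsection*{Stage 2} In Section \ref{S:vanishing} we show that the graded space of morphisms between two generators on $\cQ$ has a long gap, and that its part above the gap is the space of morphisms on $\cM$. We also modify the generators so that no morphisms of negative degree remain.

\subsubsection*{Stage 3} In Section \ref{S:equivalence} we show that the flop matches the generators on the two sides, and that it distorts the grading by less than the length of the gap. Both categories are then modules over the same truncated algebra.

\subsection{Scope and related work}

We do not prove all of Kapustin's proposal. We do not show that our equivalences satisfy the relations of the duality group, or that they exchange Wilson and 't~Hooft operators. In even degree we do not prove that $\MF(U,\xi,e)$ is independent of the presentation of $S$.

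\medskip
\noindent\emph{Dualities.} We are not aware of an earlier construction of these equivalences on a curve. The analogue of Theorem \ref{T:main} in which $C$ is replaced by a point belongs to the dualities of Hori and Tong \cite{HT}. Categorical dualities of that kind were proved by Rennemo and Segal \cite{RS}. We follow Toda \cite{To} in using matrix factorizations as the category attached to a critical locus.

\medskip
\noindent\emph{Methods.} Our vanishing theorems rest on virtual non-abelian localization \cite{HL16,HLH}. The idea of recovering a resolution of a cone from the derived category of its base is due to Kuznetsov \cite{Ku2}. The reduction of extremal weights in Section \ref{S:generators} follows \cite{HL15,SVdB}; see also \cite{PT,BPT}. Tautological complexes on the moduli of rank two bundles are studied in \cite{TT,XY}.

\section{Preliminaries}

\subsection{Notation}

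\noindent\textit{Categories.} All stacks and functors are derived, and all categories are dg-categories. We write $f(t)=f\otimes\cO(1)^t$. The subcategory \emph{generated} by a set of complexes is the smallest thick subcategory containing all of their twists. On a finite type quotient stack, the category of quasi-coherent complexes with given closed support is compactly generated by perfect complexes \cite{HR}. Generation can therefore be tested by orthogonality, and restriction of perfect complexes to an open substack is a Verdier quotient up to summands.

\medskip
\noindent\textit{Bundles.} Let $\cB$ be the stack of rank $2$ bundles whose determinant is isomorphic to $\xi$. We pull complexes back from $\cB$ to $\cM$ without changing notation. A complex on $\cB$ splits according to its \emph{central weight}, the weight of the scalar automorphisms. $F$ has central weight $1$, and $\cO(1)$ has central weight $2$.

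The letter $\delta$ always denotes an integer congruent to $\deg\xi$ modulo $2$. Let $\cS_\delta$ be the stack of extensions $0\to L_1\to F\to L_2\to0$ with $F\in\cB$ and $\deg L_1-\deg L_2=\delta$. Let $\cZ_\delta$ be the stack of the corresponding direct sums $L_1\oplus L_2$. We have morphisms $p:\cS_\delta\to\cB$ and $q:\cS_\delta\to\cZ_\delta$. For $\delta>0$, $\cS_\delta$ is the closed Harder--Narasimhan stratum of an open substack $\cB_{\leq\delta}\subset\cB$. We set
\[
\nu_\delta:=-\chi(L_1^{-1}\otimes L_2)=\delta+g-1,\qquad
\chi_\delta:=\chi(U^\vee\otimes L_2)=\eta-2\nu_\delta,\qquad
\rho_\delta:=\delta+2g-2.
\]

\medskip
\noindent\textit{Weights.} We have $\cZ_\delta\cong\Pic^{d}\times B\bG_m^2$, where $d=\deg L_1$. A complex on $\cZ_\delta$ splits into summands of weight $(w_1,w_2)$, where $L_1$ has weight $(1,0)$ and $L_2$ has weight $(0,1)$. The central weight is $w_1+w_2$, and we call $j=w_1-w_2$ the \emph{relative weight}. Exchanging $L_1$ and $L_2$ changes the signs of $\delta$ and $j$. The line bundle $\lambda:=\det R\Gamma(C,F)$ has relative weight $\delta$. For $A\in\Perf(\Pic^d)$, we write $A_k$ for the corresponding complex on $\cZ_\delta$ of weight $(-k,0)$.

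\begin{context}\label{context}
$U$ is very stable, and $\chi\geq\chi_0:=\max(64g,4n_0)$, where $n_0$ is the constant of Lemma \ref{L:semistable}. We set $\kappa:=7g$, and we let $n$ be the largest integer less than $\eta/2$. Thus $n\geq\chi/4$, and $\eta$ is $2n+1$ or $2n+2$.
\end{context}

We work in Context \ref{context} through Section \ref{S:equivalence}. It is preserved by passing to the dual data.

\subsection{The moduli of gauged maps}

\begin{lem}\label{L:smooth}
$\cM$ is smooth, and it lies over $\cB_{\leq n+g}$. On $\cZ_\delta$ we have $h^0(U^\vee\otimes L_2)\leq h_\delta:=\max(\chi_\delta,4g)$.
\end{lem}
\begin{proof}
The dual of the obstruction space at $(F,\psi)$ consists of the maps $\tilde\psi:F\to U\otimes K$ such that $\psi\tilde\psi$ is a scalar. Because $\chi>8g-8$, the slope of $F$ exceeds that of the stable bundle $U\otimes K$. So $\tilde\psi$ is not injective, and the scalar is zero. Then $\tilde\psi\psi$ is a nilpotent Higgs field on $U$, and it vanishes. If $\tilde\psi\neq0$, its kernel is a line subbundle of degree greater than $\frac12\deg\xi$ that contains the image of $\psi$. This contradicts semistability.

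If $F\in\cS_\delta$ with $\delta>0$, then $(F,\psi)$ is semistable if and only if the induced map $\bar\psi:U\to L_2$ is nonzero. The stability of $U$ then gives $\chi_\delta\geq4-4g$, and so $\delta\leq n+g$.

Finally, $h^0(U^\vee\otimes L_2)=\chi_\delta$ if $\chi_\delta>4g-4$. Otherwise, we twist by an effective divisor to bring the Euler characteristic into $(4g-4,4g]$.
\end{proof}

From now on we replace $\cB$ with $\cB_{\leq n+g}$. For $\delta>0$, let $\cM_\delta\subset\cM_{\leq\delta}\subset\cM$ be the preimages of $\cS_\delta\subset\cB_{\leq\delta}$. Let $\cM_0$ be the preimage of the semistable locus $\cB^{\rm ss}$. It is a vector bundle over $\cB^{\rm ss}$ of central weight $1$.

\subsection{Generalities on \texorpdfstring{$\Theta$}{Theta}-strata}

Let $\cS$ be a closed $\Theta$-stratum, with center $\cZ$, in a quasi-smooth quotient stack. On $\cZ$ the tangent complex of the stack splits as $\bT^+\oplus\bT^0\oplus\bT^-$, according to the sign of the weight. The part $\bT^+$ is tangent to $\cS$, and $\bT^-$ is normal to it.

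\begin{thm}[{\cite[\S2.1]{HL16}, \cite[\S6.1]{HLH}}]\label{T:local}
For a perfect complex $f$, the cohomology of $f$ with supports in $\cS$ has a finite filtration whose associated graded is, up to shift,
\[
R\Gamma\big(\cZ,\ f\otimes\Sym((\bT^+)^\vee)\otimes\Sym(\bT^-)\otimes\det\bT^-\big).
\]
\end{thm}

We also use the following facts from \cite[\S\S2--3]{HL15} and \cite[\S1.1]{HL20}.

\begin{enumerate}
\item[(F1)] A perfect complex on $\cS_\delta$ has a finite filtration whose graded pieces are the pullbacks under $q$ of the summands of its restriction to $\cZ_\delta$. The piece of lowest relative weight is a quotient. Likewise, a perfect complex on $\cM_0$ is filtered by the pullbacks of the central weight summands of its restriction to $\cB^{\rm ss}$.
\item[(F2)] Let $\delta>0$. On $\cB_{\leq\delta}$, the complex $p_*q^*A_k$ has relative weights in $[-k,2\nu_\delta-k]$, and its part of lowest weight is $A_k$. Its dual is a twist of a complex $p_*q^*A'_{2\nu_\delta-k}$, and every $A'$ occurs in this way.
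\item[(F3)] Let $\delta>0$, and let $J$ be an interval containing at least $2\nu_\delta$ integers. Consider the perfect complexes on $\cB_{\leq\delta}$ whose relative weights on $\cZ_\delta$ lie in $J$. Restriction from this category to $\Perf(\cB_{\leq\delta}\setminus\cS_\delta)$ is a Verdier quotient. Its kernel is generated by those $p_*q^*A_k$ whose relative weights lie in $J$.
\end{enumerate}

Suppose that $f$ has a single central weight, and that its part of lowest relative weight on $\cZ_\delta$ is $A_k(t)$. Then (F1) and adjunction give a morphism
\begin{equation}\label{E:lowest}
f\to p_*q^*A_k(t)\quad\text{on }\cB_{\leq\delta}.
\end{equation}
For $\delta>0$, it is an isomorphism on parts of lowest weight by (F2).

\section{Generators for the window}\label{S:generators}

Let $\bV_d$ be the Atiyah--Bott complex on $\Pic^d\times\cB$ with fiber $R\Gamma(C,F\otimes L)$ at $(L,F)$. The \emph{transforms} of a perfect complex $\mathcal H$ on $\Pic^d\times\cB$ are the complexes $\mathrm{pr}_*(A\otimes\mathcal H)(t)$ on $\cB$, for $A\in\Perf(\Pic^d)$ and $t\in\bZ$. We use the same word when $\Pic^d$ is replaced by another smooth projective variety.

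\begin{defn}\label{D:standard}
The \emph{standard complexes} of type $+$ and of type $-$ are the transforms of the following kernels.
\[
\begin{array}{llll}
&\text{type }+&\text{type }-&\\[2pt]
\text{(i)}&\wedge^k\bV_d&(\wedge^k\bV_d)^\vee&0\leq k\leq n,\ d\in\bZ,\\[2pt]
\text{(ii)}&\lambda\otimes(\wedge^k\bV_d)^\vee&\lambda^{-1}\otimes\wedge^k\bV_d&0\leq k\leq\kappa,\ d\in\bZ,\\[2pt]
\text{(iii)}&\wedge^{n+1}\bV_d,\ \ \rk\bV_d=\rho_\delta\quad&(\wedge^{n+1}\bV_d)^\vee,\ \ \rk\bV_d=\eta-\delta\quad&0<\delta\leq n-\kappa.
\end{array}
\]
The kernels (iii) are included only when $\eta$ is even.
\end{defn}

The main result of this section is the following. Its proof is at the end of the section.

\begin{prop}\label{P:generation}
The standard complexes of either type generate $\cW$.
\end{prop}

\subsection{Atiyah--Bott complexes}

Let $\cT_m\subset\Perf(\cB)$ be generated by the transforms of $\wedge^k\bV_d$, for all $k\leq m$ and all $d$. Its objects have $|j|\leq m$ on every $\cZ_\delta$.

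\begin{lem}\label{L:tautological}
$\cT_m$ is closed under duals, and $\cT_m\otimes\cT_{m'}\subset\cT_{m+m'}$.
\end{lem}
\begin{proof}
Let $\Pi_a=F_{x_1}\otimes\dots\otimes F_{x_a}$, a bundle on $C^a\times\cB$. We will show that $\cT_m$ is generated by the transforms of $\Pi_a$ for $a\leq m$. Both claims then follow, because $F^\vee\cong F\otimes\det F^{-1}$.

The transforms of $\wedge^k\bV_d$ are summands of transforms of $\bV_d^{\otimes k}$, and these are transforms of $\Pi_k$. Conversely, we show by induction on $a$ that the transforms of $\wedge^k\bV_d\otimes\Pi_a$ lie in $\cT_{k+a}$. As $(L,x)$ varies in $\Pic^d\times C$, the complex $\wedge^{k+1}R\Gamma(F\otimes L(x))$ is pulled back from $\Pic^{d+1}\times\cB$, and it has a filtration with graded pieces
\[
\wedge^{k+1}\bV_d,\qquad \wedge^k\bV_d\otimes F_x,\qquad \wedge^{k-1}\bV_d\,(1).
\]
Both statements hold up to line bundles on $\Pic^d\times C$. We tensor with $\Pi_{a-1}$ and apply the inductive hypothesis to the total complex and to the two outer pieces.
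\end{proof}

\subsection{Complexes supported on the strata}

Let $\delta\geq0$ and $d=\frac12(\deg\xi+\delta)$. The complex $\bK=R\Gamma(C,F\otimes L^{-1})$ on $\Pic^d\times\cB$ has rank $-\rho_\delta$. Its derived projectivization $\pi:\bP(\bK)\to\Pic^d\times\cB$ parameterizes nonzero maps $L\to F$ up to scale. For $A\in\Perf(\Pic^d)$ and $k\in\bZ$, we define
\[
E_{\delta,k}(A):=\mathrm{pr}_*\big(A\otimes\pi_*\cO_\pi(k)\big)\in\Perf(\cB).
\]
Over $\cB_{\leq\delta}$ we have $\bP(\bK)=\cS_\delta$, where $\cB_{\leq0}=\cB^{\rm ss}$. Hence $E_{\delta,k}(A)$ restricts there to $p_*q^*A_k$.

\begin{lem}\label{L:eisenstein}
\begin{enumerate}
\item $E_{\delta,k}(A)$ is an extension of an object of $\lambda\otimes\cT_{\rho_\delta-k}$ by a transform of $\wedge^k\bV_{d'}$, where $\rk\bV_{d'}=\rho_\delta$. The first term is absent if $k>\rho_\delta$, and the second is absent if $k<0$.
\item If $\delta'\geq\delta>0$, then the weights of $E_{\delta,k}(A)$ on $\cZ_{\delta'}$ have the form $(i-k,-i)$, with $0\leq i\leq\frac12(\delta+\delta')+g-1$.
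\end{enumerate}
\end{lem}
\begin{proof}
Write $\bK=[K_0\to K_1]$, and push forward the Koszul resolution of $\bP(\bK)\subset\bP(K_0)$. Separating $H^0$ from the top cohomology gives the Eagon--Northcott triangle (cf.\ \cite[Thm.~5.6]{Ji})
\[
\Sym^k(\bK^\vee)\to\pi_*\cO_\pi(k)\to\det\bK\otimes\Sym^{\rho_\delta-k}(\bK)[\rho_\delta+1].
\]
Serre duality identifies $\bK^\vee$ with $\bV_{d'}(-1)[1]$, and $\det\bK$ is a twist of $\lambda$, both up to line bundles on $\Pic^d$. With Lemma \ref{L:tautological}, this proves (1).

Over $\cZ_{\delta'}$ we have $\bK=\bK_1\oplus H[-1]$. Here $\bK_1$ has weight $(1,0)$, and $H=H^1(L_2\otimes L^{-1})$ is a vector bundle of weight $(0,1)$ and rank $\frac12(\delta+\delta')+g-1$. So $\bP(\bK)$ is the derived zero locus of the zero section of $H\otimes\cO_\pi(1)$ on $\bP(\bK_1)$. The $i$-th term of its Koszul complex contributes the weight $(i-k,-i)$.
\end{proof}

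Let $\cK_m\subset\Perf(\cB^{\rm ss})$ consist of the complexes with $|j|\leq m$ on $\cZ_0$. There is no condition if $\deg\xi$ is odd.

\begin{lem}\label{L:semistable}
There is a constant $n_0$, depending only on $C$, such that the restriction of $\cT_m$ generates $\cK_m$ for all $m\geq n_0$.
\end{lem}
\begin{proof}
Up to twisting, $\cB^{\rm ss}$ depends only on the parity of $\deg\xi$. It is the quotient of a quasi-projective scheme by a general linear group. The standard representation corresponds to $R\Gamma(F\otimes L)$, and $\det R\Gamma(F\otimes L')$ is ample on that scheme, for $\deg L'\gg\deg L\gg0$. By Lemma \ref{L:tautological}, the union of the $\cT_m$ therefore generates $\Perf(\cB^{\rm ss})$.

Fix $x\in C$, and let $G$ be the pullback of a generator of the perfect complexes on the good moduli space. Then $\cK_{2g-2}$ is generated by the finitely many complexes $\Sym^iF_x\otimes G$ with $i\leq2g-2$. Indeed, this can be checked \'etale locally on the good moduli space, where it follows by taking minimal resolutions on Luna slices. So there is an $n_0\geq2g-2$ such that $\cK_{2g-2}$ lies in the category generated by $\cT_{n_0}$.

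It remains to show that $\cK_m$ is generated by $\cK_{m-1}$ and $\cT_m$ when $m>2g-2$ and $\deg\xi$ is even. By Lemma \ref{L:eisenstein}(1), $E_{0,m}(A)$ lies in $\cT_m$. Its part of relative weight $-m$ on $\cZ_0$ is the transform of $A$ by $\Sym^m(R\Gamma(L_1\otimes L^{-1})^\vee)$. By the same triangle, this kernel is the structure sheaf of the diagonal $\{L\cong L_1\}$. So this part is isomorphic to $A_m$.

Let $f\in\cK_m$ have a single central weight, and let $A_m(t)$ be its part of relative weight $-m$. The morphism \eqref{E:lowest} is split injective on the parts of weight $-m$, by the counit of the adjunction. Since these parts are isomorphic, it is an isomorphism on them. The fiber of \eqref{E:lowest} has no relative weight $-m$, and by symmetry it has no relative weight $m$.
\end{proof}

\begin{lem}\label{L:weights}
If $|\delta'|\leq n-\kappa$, then the relative weights on $\cZ_{\delta'}$ of any two standard complexes of the same type differ by less than $\eta$. If $|\delta'|>n-\kappa$, then they satisfy $|j|\leq|\delta'|+\kappa$.

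A standard complex \emph{(iii)} with index $\delta$ has $|j|\leq n$ on $\cZ_{\delta'}$ for $0\leq\delta'<\delta$. On $\cZ_\delta$ it has $-n-1\leq j\leq n$, and its part of relative weight $-n-1$ can be any complex $A_{n+1}(t)$.
\end{lem}
\begin{proof}
The complexes (i) have $|j|\leq n$, the complexes (ii) have $|j|\leq|\delta'|+\kappa$, and the complexes (iii) have $|j|\leq n+1$. So it suffices to prove the claims about (iii), and to show that these complexes have $j\leq n$ when $0\leq\delta'\leq n-\kappa$.

In type $+$ they are the twists of the $E_{\delta,n+1}(A)$, and Lemma \ref{L:eisenstein} applies. In type $-$, the summands $R\Gamma(L_1\otimes L)$ and $R\Gamma(L_2\otimes L)$ of $\bV_d$ have ranks
\[
n+1+\tfrac12(\delta'-\delta)\quad\text{and}\quad n+1-\tfrac12(\delta'+\delta).
\]
These ranks are at least $g$, so both summands are vector bundles. The $(n+1)$-st exterior power of the second is always zero. That of the first is zero for $\delta'<\delta$. For $\delta'=\delta$ it is $\det R\Gamma(L_1\otimes L)$. This is a Poincar\'e bundle up to line bundles on the factors, so it is the kernel of an equivalence.
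\end{proof}

In particular, all standard complexes lie in $\cW$.

\subsection{Proof of generation}

\begin{lem}\label{L:criterion}
A set $\cG$ of objects of $\cW$ generates $\cW$ if the following hold.
\begin{enumerate}
\item The category generated by $\cG|_{\cM_0}$ contains the restriction of $\cT_n$.
\item For each $0<\delta\leq n+g$ there are $h_\delta$ consecutive integers $k$ such that the category generated by $\cG|_{\cM_{\leq\delta}}$ contains $p_*q^*A_k$ for all $A$.
\end{enumerate}
\end{lem}
\begin{proof}
$\cM_\delta$ is quasi-affine over $\cS_\delta$. By (F1), the pullbacks of the $A_k$, for all $k$, generate $\Perf(\cM_\delta)$. Zariski locally on $\Pic^d$, Lemma \ref{L:smooth} shows that $\bar\psi$ is a nowhere vanishing section of a trivial bundle of weight $(0,1)$ and rank at most $h_\delta$. Its Koszul complex shows that $h_\delta$ consecutive values of $k$ suffice. This local argument is enough because $A$ is arbitrary.

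The complexes in (2) therefore generate the perfect complexes on $\cM_{\leq\delta}$ that are supported on $\cM_\delta$. By descending induction on $\delta$, the category generated by $\cG$ contains all perfect complexes that vanish on $\cM_0$. The restriction of any object of $\cW$ to $\cM_0$ is filtered by objects of $\cK_n$, by (F1). We conclude using (1) and Lemma \ref{L:semistable}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:generation}]
Condition (1) of Lemma \ref{L:criterion} holds by Lemma \ref{L:tautological}. We check (2).

\medskip
\noindent\textit{Type $+$.} By Lemmas \ref{L:tautological} and \ref{L:eisenstein}, the subcategory of $\Perf(\cB)$ generated by the standard complexes contains
\begin{equation}\label{E:list}
\begin{cases}
E_{\delta,k}(A)&\text{for }\rho_\delta-\kappa\leq k\leq n,\\
E_{\delta,k}(A)^\vee&\text{for }\rho_\delta<k\leq n,\\
E_{\delta,n+1}(A)&\text{if $\eta$ is even and }\delta\leq n-\kappa.
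\end{cases}
\end{equation}
Suppose that $n-\kappa<\delta\leq n+g$. The first line provides $n-\delta+\kappa-2g+3$ consecutive values of $k$. This number is at least $4g$. It is also at least $\chi_\delta$, because $\chi_\delta\leq2(n-\delta)-2g+4$.

Suppose that $\delta\leq n-\kappa$, so that $h_\delta=\chi_\delta$. By (F2), the first two lines provide all $k\in[2\nu_\delta-n,n]$. This is $\chi_\delta$ values if $\eta$ is odd, and $\chi_\delta-1$ values if $\eta$ is even. In the second case, the last line provides one more.

\medskip
\noindent\textit{Type $-$.} We dualize the first two lines of \eqref{E:list}. This preserves the interval $[2\nu_\delta-n,n]$. So we only need the value $k=n+1$, when $\eta$ is even and $\delta\leq n-\kappa$.

For such $\delta$, let $\cK^\delta\subset\Perf(\cB_{\leq\delta})$ consist of the complexes with $|j|\leq n$ on $\cZ_{\delta'}$ for all $0\leq\delta'\leq\delta$. It contains the standard complexes (i) and (ii). They generate it, by Lemma \ref{L:semistable}, (F3), and ascending induction on $\delta$. By Lemma \ref{L:weights}, there is a standard complex $f$ in (iii) whose lowest part on $\cZ_\delta$ is $A_{n+1}$. The fiber of \eqref{E:lowest} lies in $\cK^\delta$. Hence $p_*q^*A_{n+1}$ lies in the category generated by the standard complexes.
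\end{proof}

\section{Vanishing theorems}\label{S:vanishing}

\subsection{The gap}

\begin{prop}\label{P:gap}
Let $f_1,f_2$ be standard complexes of the same type, with central weights $c_1,c_2$, and let $c=c_2-c_1$.
\begin{enumerate}
\item If $c<-2\kappa$, then $\RHom_\cM(f_1,f_2)=0$.
\item If $c>-\chi+2\kappa$, then $\RHom_\cM(f_1,f_2)\to\RHom_\cQ(f_1,f_2)$ is an isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
Let $f=f_1^\vee\otimes f_2$. Call $\delta$ \emph{bad} if $f$ has a weight on $\cZ_\delta$ with
\[
w_1\geq\nu_\delta\quad\text{and}\quad w_2\leq\nu_\delta-\eta.
\]
Such a weight has $j\geq\eta$. By Lemma \ref{L:weights} this forces $|\delta|>n-\kappa$, and hence $j\leq2|\delta|+2\kappa$. If some $\delta>0$ is bad, then $c=2w_1-j\geq-2\kappa$. If some $\delta\leq0$ is bad, then $c=2w_2+j\leq2g-2-2\eta+2\kappa\leq-\chi+2\kappa$.

\medskip
\noindent\textit{Proof of (1).} Let $\mathfrak M\to\cB$ be the derived total space of $\RHom(U,F)$. Functions on its fibers have central weight at most $0$, so $R\Gamma(\mathfrak M,f)=0$. The complement of $\cM$ in $\mathfrak M$ is a union of $\Theta$-strata indexed by $\delta>0$. They parameterize $F\in\cS_\delta$ together with $\psi:U\to L_1$, and their centers are the $\cZ_\delta$. We have
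\begin{equation}\label{E:tangent}
\bT^+=\RHom(U,L_1)\oplus\RHom(L_2,L_1)[1],\qquad
\bT^-=\RHom(U,L_2)\oplus\RHom(L_1,L_2)[1].
\end{equation}
The weight of $\det\bT^-$ is $(-\nu_\delta,\nu_\delta+\chi_\delta)=(-\nu_\delta,\eta-\nu_\delta)$. The weights of $(\bT^+)^\vee$ and $\bT^-$ are $(-1,0)$, $(-1,1)$, and $(0,1)$. So the complex in Theorem \ref{T:local} has a part of weight $(0,0)$ only if $\delta$ is bad. No $\delta>0$ is bad, so $R\Gamma(\cM,f)=0$.

\medskip
\noindent\textit{Proof of (2).} The complement of $\cQ$ in $\cM$ is also a union of $\Theta$-strata. The closed stratum is $\{\psi=0\}=\cB^{\rm ss}$. Its normal bundle has rank $\chi$ and central weight $1$, so it contributes only if $c\leq-\chi$.

On the other strata $\psi$ has generic rank $1$, and the saturation $L_1$ of its image defines a point of $\cS_\delta$ with $\delta\leq0$. The center is the complement of the zero section in the total space of $\RHom(U,L_1)$ over $\cZ_\delta$. Here $\bT^+=\RHom(L_2,L_1)[1]$, and $\bT^-$ is an extension of the two summands of $\bT^-$ in \eqref{E:tangent}.

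The cohomology of the center differs from that of the total space by the cohomology with supports in the zero section. The total space gives the same weights as in (1), so it contributes only if $\delta$ is bad. The zero section gives central weights at least $c+\chi(U^\vee\otimes L_1)+\chi(U^\vee\otimes L_2)=c+\chi>0$. So no stratum contributes.
\end{proof}

\subsection{Positively graded generators}

The standard complexes can have morphisms of slightly negative degree. These would obstruct the truncation argument in Section \ref{S:equivalence}, so we remove them.

\begin{prop}\label{P:positive}
There is a set $\cG\subset\Perf(\cB)$ that generates $\cW$ and has the following properties.
\begin{enumerate}
\item Each object of $\cG$ has a single central weight $c$, with $|c|\leq n+1$. It lies in the thick subcategory spanned by the standard complexes of type $+$ and central weight $c$.
\item $\RHom_\cM(f_1,f_2(t))=0$ for all $f_1,f_2\in\cG$ and all $t<0$.
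\end{enumerate}
\end{prop}
\begin{proof}
Let $a_\delta=-\lfloor\delta/2\rfloor$ and $b_\delta=a_\delta+\nu_\delta$. As $\delta$ increases by $2$, $a_\delta$ decreases by $1$ and $b_\delta$ increases by $1$. Call a complex \emph{centered} if it has $w_1\in[a_\delta,b_\delta]$ on $\cZ_\delta$ for all $\delta>0$.

Let $\bar E_{\delta,k}(A)=E_{\delta,k}(A)(k+a_\delta)$. By Lemma \ref{L:eisenstein}(2), it has $w_1\in[a_\delta,b_{\delta'}]$ on $\cZ_{\delta'}$ for $\delta'\geq\delta$. Similarly, a twist of $E_{\delta,k}(A)^\vee$ has $w_1\in[a_{\delta'},b_\delta]$. So each complex in \eqref{E:list} has a centered twist, and we put these twists in $\cG$. Their central weights have the form $k+2a_\delta$ with $\min(\rho_\delta-\kappa,2\nu_\delta-n)\leq k\leq n+1$. They therefore lie in $[-n,n+1]$.

Now let $f\in\cT_n$ have central weight $c\in\{0,1\}$. We make it centered without changing it on $\cB^{\rm ss}$. Suppose that $w_1=a_\delta-t$ occurs on $\cZ_\delta$ with $t\geq1$. Choose $t$ maximal, and then $\delta$ maximal. The relative weight is $-k$, where $k=c-2a_\delta+2t$, and $\delta<k\leq n$. Then \eqref{E:lowest} gives a morphism
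\[
f\to f':=\bar E_{\delta,k}(A)(-t)
\]
on $\cB_{\leq\delta}$. For $\delta'>\delta$, the complex $f^\vee\otimes f'$ has $w_1<\nu_{\delta'}$ on $\cZ_{\delta'}$, by our choices. By Theorem \ref{T:local} it has no cohomology with supports in $\cS_{\delta'}$, so the morphism extends to $\cB$. We replace $f$ with its fiber. This removes the chosen weight. The complex $f'$ has $j\geq-n$, it satisfies all of the upper bounds, and on the deeper strata it violates the lower bound by less than $t$. So this process terminates.

The upper bounds are treated dually. A weight $w_1=b_\delta+t$ with $t\geq1$ has relative weight $k=2b_\delta+2t-c$, and $\rho_\delta<k\leq n$. It is removed by a twist of $E_{\delta,k}(A)^\vee$, which has $j\leq n$ and satisfies all of the lower bounds. We add the resulting centered complexes to $\cG$. Only twists of complexes in \eqref{E:list} were used, so (1) holds. The set $\cG$ generates $\cW$ by Lemma \ref{L:criterion}.

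For (2), let $f=f_1^\vee\otimes f_2(t)$ with $t<0$. Each $\cM_\delta$ is a $\Theta$-stratum in $\cM_{\leq\delta}$, for the cocharacter that scales $L_1$. The complex $\bT^+$ has $w_1=1$, and $\bT^-$ is a bundle of rank $\nu_\delta$ with $w_1=-1$. Since $f$ has $w_1\leq\nu_\delta+t<\nu_\delta$, Theorem \ref{T:local} gives $R\Gamma(\cM,f)=R\Gamma(\cM_0,f)$. On $\cM_0$ the complex $f$ is either zero or has central weight at most $1+2t<0$. So it has no cohomology.
\end{proof}

\section{The equivalence}\label{S:equivalence}

\subsection{The flop of Quot schemes}

Let $\cY$ be the derived stack of pairs $(\cF,\psi)$, where $\cF$ is a coherent sheaf of rank $2$ with determinant isomorphic to $\xi$, and $\psi:U\to\cF$ is generically surjective. It is a quasi-smooth quotient stack of finite type. Let $\cE$ be the fiber of $\psi$. Up to a trivial term that accounts for the determinant, the tangent complex of $\cY$ is $\RHom(\cE,\cF)$.

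The open substack where $\cF$ is locally free is $\cQ$. The open substack where $\psi$ is surjective is $\cQ^\sharp$, with $F^\sharp=\cE^\vee$. We glue along these open substacks to get a non-separated stack
\[
\cX:=\cM^\sharp\cup_{\cQ^\sharp}\cY\cup_{\cQ}\cM.
\]
The complex $\cE$ extends to $C\times\cX$. It is $(F^\sharp)^\vee$ on $\cM^\sharp$, and it is the fiber of $U\to F$ on $\cM$.

The canonical map $\wedge^2U\to\det\cF$ extends $b$ to $\cY$. Under the isomorphism $\det\cE\otimes\det\cF\cong\det U$, it agrees with the Hitchin morphism of $\cQ^\sharp$. Indeed, $\cQ^\sharp$ is smooth, so we may check this at the generic point of $C$, where it is the duality of Pl\"ucker coordinates. Hence $\cX$ is a stack over $\bA/\bG_m$.

We now apply the type $+$ formulas of Definition \ref{D:standard} with $\cE^\vee$ in place of $F$. This extends each standard complex of type $+$ on $\cM^\sharp$ to a perfect complex on $\cX$, which we call its \emph{standard extension}. Let $\cP_c\subset\Perf(\cX)$ be the thick subcategory spanned by the extensions of the standard complexes of central weight $c$. Let $\cP$ be the thick subcategory spanned by all of the $\cP_c$.

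\begin{lem}\label{L:flop}
For $G_1,G_2\in\cP$, the restriction maps from $\RHom_\cY(G_1,G_2)$ to $\RHom_\cQ(G_1,G_2)$ and to $\RHom_{\cQ^\sharp}(G_1,G_2)$ are isomorphisms.
\end{lem}
\begin{proof}
The complement of $\cQ^\sharp$ is $\Theta$-stratified by the length $i>0$ of the cokernel of $\psi$. The complement of $\cQ$ is $\Theta$-stratified by the length $i>0$ of the torsion of $\cF$. On the centers of both, $\cF=\cF_0\oplus T$, where $T$ is torsion of length $i$ and $\psi$ lands in $\cF_0$. So $\cE=\cE_0\oplus T[-1]$.

We compute weights for the $\bG_m$ that scales $T$. The moving parts of the tangent complex are $\RHom(\cE_0,T)$ and $\RHom(T,\cF_0)[1]$. They have weights $1$ and $-1$, and each has rank $2i$. By Theorem \ref{T:local}, a complex with weights in $(-2i,2i)$ has no cohomology with supports in either stratum.

The moving part of $R\Gamma(\cE^\vee\otimes L)$ is $H^0(\mathcal Ext^1(T,L))$, which is a vector bundle of rank $i$ and weight $-1$. Hence all exterior powers of $R\Gamma(\cE^\vee\otimes L)$ have weights in $[-i,0]$. The determinant has weight $-i$, and $\cO(1)$ has weight $0$. So every standard extension has weights in $[-i,0]$, and $G_1^\vee\otimes G_2$ has weights in $[-i,i]$.
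\end{proof}

Let $m:=\eta/2+g$. Since $\chi\geq64g$, we have
\begin{equation}\label{E:room}
m+2\kappa<\chi/2.
\end{equation}

\begin{lem}\label{L:distortion}
For each standard extension $G\in\cP_c$ there is a $\sigma\in[0,m]$ such that $G|_\cM$ is filtered by standard complexes of type $-$ with central weights in $[c-\sigma-m,\,c-\sigma]$. The restriction of $\cP$ to $\cM$ generates $\cW$.
\end{lem}
\begin{proof}
On $\cM$, Serre duality gives a triangle
\[
R\Gamma(U^\vee\otimes L)\to R\Gamma(\cE^\vee\otimes L)\to R\Gamma(F\otimes K\otimes L^{-1})^\vee.
\]
The first term is pulled back from $\Pic^d$, and we write $\bV^\vee$ for the last. So $\wedge^kR\Gamma(\cE^\vee\otimes L)$ is filtered by the $(\wedge^i\bV)^\vee$ with $0\leq i\leq k$, tensored with complexes on $\Pic^d$. The piece with $i=k$ is $(\wedge^k\bV)^\vee$ itself. Also, $\det R\Gamma(\cE^\vee)$ is a twist of $\lambda^{-1}$. Finally,
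\begin{equation}\label{E:ranks}
\chi(F^\sharp\otimes L)+\rk\bV=\deg\xi^\sharp+\deg\xi=\eta+2g-2,
\end{equation}
so rank $\rho_\delta$ on $\cM^\sharp$ corresponds to rank $\eta-\delta$ on $\cM$. Thus the graded pieces of $G|_\cM$ are standard of type $-$. By induction on $k$, the restriction of $\cP$ generates the same category as all standard complexes of type $-$. This category is $\cW$, by Proposition \ref{P:generation}.

In cases (i) and (iii), the central weight of the $i$-th piece is $c-k-i$, and we take $\sigma=k$. In case (ii) it is $c-(\eta+2g-2)+k+i$, by \eqref{E:ranks}. Here $i\leq k\leq\kappa$, and we take $\sigma=m$.
\end{proof}

\begin{prop}\label{P:comparison}
Let $G_1\in\cP_{c_1}$ and $G_2\in\cP_{c_2}$, and let $c=c_2-c_1$.
\begin{enumerate}
\item If $c<-2\kappa$, then $\RHom(G_1,G_2)$ vanishes on $\cM^\sharp$ and on $\cM$.
\item If $c>-\chi+2\kappa$, then the restriction maps identify the complexes $\RHom(G_1,G_2)$ on $\cX$, $\cM^\sharp$, $\cQ^\sharp$, $\cY$, $\cQ$, and $\cM$.
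\end{enumerate}
\end{prop}
\begin{proof}
Both claims are stable under cones and summands. So we may assume that $G_1$ and $G_2$ are standard extensions, with constants $\sigma_1,\sigma_2$ as in Lemma \ref{L:distortion}. Let $c'=c-\sigma_2+\sigma_1$. Then $c$ lies within $m$ of $c'$. So does the difference of the central weights of any graded pieces of $G_2|_\cM$ and $G_1|_\cM$.

If $c'\leq-\chi/2$, then all of these numbers are less than $-2\kappa$, by \eqref{E:room}. Proposition \ref{P:gap}(1) shows that $\RHom$ vanishes on both $\cM^\sharp$ and $\cM$. If moreover $c>-\chi+2\kappa$, then it vanishes on $\cQ^\sharp$ by Proposition \ref{P:gap}(2). It then vanishes on $\cY$ and $\cQ$ by Lemma \ref{L:flop}, and on $\cX$ by Mayer--Vietoris.

If $c'>-\chi/2$, then all of these numbers are greater than $-\chi+2\kappa$. Proposition \ref{P:gap}(2) applies to both $\cM^\sharp$ and $\cM$. With Lemma \ref{L:flop} and Mayer--Vietoris, it identifies all six complexes. If moreover $c<-2\kappa$, then they vanish by Proposition \ref{P:gap}(1) for $\cM^\sharp$.
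\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

Let $R=\Sym(\bA^\vee)$, graded in non-negative degrees. On any stack over $\bA/\bG_m$, the complexes $\bigoplus_t\RHom(G_1,G_2(t))$ enrich $\Perf$ in graded $R$-modules. If a set of objects generates a subcategory, then that subcategory is the category of perfect graded modules over the enriched category on those objects. This identification is linear over $\Perf(\bA/\bG_m)$.

\medskip
\noindent\textit{Construction of $\Phi$.} Apply Proposition \ref{P:positive} to $\cM^\sharp$. By Proposition \ref{P:comparison}(2), restriction from $\cP_c$ to $\cM^\sharp$ is fully faithful. So each object of $\cG$ lifts to some $\cP_c$ with $|c|\leq m$, and we regard $\cG$ as a set of complexes on $\cX$. Truncation to non-negative degrees is a lax monoidal functor on graded $R$-modules. We can therefore define a graded $R$-linear category $\cA$, with objects $\cG$ and morphisms
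\[
\cA(G_1,G_2)=\bigoplus_{t\geq0}\RHom_\cX(G_1,G_2(t)).
\]
For $t\geq0$, the difference of central weights is at least $-2m>-\chi+2\kappa$. So these morphisms agree with those on $\cM^\sharp$ and on $\cM$. For $t<0$ there are no morphisms on $\cM^\sharp$, by Proposition \ref{P:positive}. There are none on $\cM$ either, because one of the two cases of Proposition \ref{P:comparison} always applies.

Thus $\cA$ is the full enriched subcategory on $\cG$ both in $\Perf(\cM^\sharp)$ and in $\Perf(\cM)$. It follows that $\cW^\sharp$ is the category of perfect graded $\cA$-modules. We obtain a $\Perf(\bA/\bG_m)$-linear functor $\widetilde\Phi:\cW^\sharp\to\cP$. Its restriction to $\cM^\sharp$ is the identity, and its restriction to $\cM$ is a fully faithful functor $\Phi:\cW^\sharp\to\cW$.

\medskip
\noindent\textit{Essential surjectivity.} Let $G\in\cP_c$, and write $G^\sharp=G|_{\cM^\sharp}$. By Lemma \ref{L:distortion}, it suffices to show that $\Phi(G^\sharp)\cong G|_\cM$. Choose $t_0$ with $c+2t_0\in\{-\chi/2,\,1-\chi/2\}$. By \eqref{E:room} and Proposition \ref{P:comparison}, the $\cA$-module corresponding to $G^\sharp$ is
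\[
G_1\longmapsto\bigoplus_{t\geq t_0}\RHom_\cX(G_1,G(t)).
\]
Its inclusion into the sum over all $t$ is adjoint to a morphism $u:\widetilde\Phi(G^\sharp)\to G$, which is an isomorphism on $\cM^\sharp$. By Lemma \ref{L:flop}, $u$ is an isomorphism on $\cY$, and hence on $\cQ$.

For $G_2\in\cG$ of central weight $c_2$, consider
\[
u^*:\RHom_\cM(G,G_2(t))\to\RHom_\cM(\Phi(G^\sharp),G_2(t))\cong\RHom_{\cM^\sharp}(G,G_2(t)).
\]
If $c_2+2t-c>-\chi+2\kappa$, then both sides restrict isomorphically to $\cQ$. Otherwise both sides vanish. So $u^*$ is an isomorphism, and the cone $D$ of $u|_\cM$ is left orthogonal to the image of $\Phi$. Hence $G|_\cM\cong\Phi(G^\sharp)\oplus D$. The complex $D$ vanishes on $\cQ$, and the endomorphisms of $G$ on $\cM$ and on $\cQ$ agree. Therefore $D=0$.

Finally, $\cO$ lies in $\cP_0$, and $\cE^\vee_x\cong\cone\big(R\Gamma(\cE^\vee(-x))\to R\Gamma(\cE^\vee)\big)$ lies in $\cP_1$. This gives the stated values of $\Phi$. \qed

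\section{Triality for the moduli of vortices}\label{S:triality}

\subsection{Landau--Ginzburg models}

\begin{defn}\label{D:MF}
For $e\in\bA^\vee$, let $\iota:\cM_e\to\cM$ be the derived zero locus of $e\circ b$. Consider the coherent complexes $G$ on $\cM_e$ with $\iota_*G\in\cW$. We define $\MF(U,\xi,e)$ to be the idempotent completion of the Verdier quotient of this category by the thick subcategory spanned by $\iota^*\cW$.
\end{defn}

When $\deg\xi$ is odd, this is the graded singularity category of $\cM_e$. That is one of the standard models for graded matrix factorizations \cite{Or,Hi}.

By Serre duality, $\bA^\vee=H^1(\wedge^2U\otimes K\otimes\xi^{-1})$. So $e$ is the class of an orthogonal extension
\begin{equation}\label{E:extension}
0\to U\otimes K\otimes\xi^{-1}\to S(U,\xi,e)\to U^\vee\to0,
\end{equation}
in which the subbundle is Lagrangian. The same class defines $S(U^\sharp,\xi^\sharp,e)$.

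\begin{lem}\label{L:reduction}
Let $S$ and $S^\sharp$ be two of the orthogonal bundles of a $\PSO_8$-bundle $P$. There are data with $U$ very stable and $\chi$ arbitrarily large such that $S\cong S(U,\xi,e)$ and $S^\sharp\cong S(U^\sharp,\xi^\sharp,e)$, up to twisting by line bundles.
\end{lem}
\begin{proof}
Let $H\subset\PSO_8$ be the maximal parabolic subgroup attached to the third outer node. We write $\mathfrak h\subset\mathfrak g$ for the Lie algebras, and $\mathfrak u$ for the nilradical. In each of the two given projective representations, $H$ is the stabilizer of a Lagrangian. It is the quotient of $(\GL_4\times\bG_m)\ltimes\wedge^2\bC^4$ by a central $\bG_m$. The diagram automorphism that exchanges the two nodes preserves $H$. It dualizes $\bC^4$ and acts trivially on $\mathfrak u$. Since the Brauer group of $C$ vanishes, a reduction of $P$ to $H$ gives data $(U,\xi,e)$ presenting both $S$ and $S^\sharp$. The bundle associated to $\mathfrak g/\mathfrak h$ is $\wedge^2U^\vee\otimes\xi$, of degree $\frac32(\chi+8g-8)$.

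We can prescribe a reduction at any finite set of points, because $P$ is trivial near that set and $\PSO_8/H$ is rational and homogeneous. The conjugates of $\mathfrak h$ have zero intersection. So finitely many conditions ensure that no nonzero element of $H^0(\mathrm{ad}(P)\otimes K)$ lies in $\mathfrak h$. Reductions of bounded degree form a family of finite type, so further general conditions force $\chi$ to be large.

For such a reduction, $H^1(\mathfrak g/\mathfrak u)=H^0(\mathfrak h\otimes K)^\vee=0$. Hence the space of reductions of $P$ is smooth at this point, and so is its morphism to the stack of Levi bundles. A nearby reduction has $U$ very stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:triality}]
Choose the data as in Lemma \ref{L:reduction}, with $\chi\geq\chi_0$.

For (1), split \eqref{E:extension} smoothly, and write a smooth section of $F\otimes S$ as $Q=(\psi,\tilde\psi)$. The bundle $F\otimes S$ has a symplectic form valued in $K$. Vortices are the critical points, with respect to $Q$ and the holomorphic structure of $F$, of the functional
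\[
\frac12\int_C\langle Q,\bar\partial Q\rangle=\int_C\langle\tilde\psi,\bar\partial\psi\rangle+\int_C\langle e,\wedge^2\psi\rangle.
\]
The constraint $\bar\partial\psi=0$ is transverse at semistable points, by Lemma \ref{L:smooth}. So a point of $\cM$ is critical for $e\circ b$ if and only if there is a Lagrange multiplier $\tilde\psi$ that makes $Q$ a vortex, and then $\tilde\psi$ is unique.

Suppose that $\psi$ factors through a line subbundle $L$ of degree greater than $\frac12\deg\xi$. Then the image of $Q$ in $(F/L)\otimes S$ lies in $\Hom(L,U\otimes K)=0$. So the two notions of semistability agree.

For (2), a coherent complex $G$ on $\cM_e$ with $\iota_*G\in\cW$ is the same as a module in $\cW$ over the Koszul algebra $\cone(e:\cO(-1)\to\cO)$. This is an algebra in $\Perf(\bA/\bG_m)$, and the objects of $\iota^*\cW$ are the free modules. So $\MF(U,\xi,e)$ depends only on $\cW$ as a $\Perf(\bA/\bG_m)$-linear category, and Theorem \ref{T:main} applies.
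\end{proof}

\subsection{The case of odd degree}

\begin{prop}\label{P:independence}
Let $\deg\xi$ be odd. Up to equivalence, $\MF(U,\xi,e)$ is the same for all presentations \eqref{E:extension} of a given $S$ with $U$ very stable and $\chi$ sufficiently large.
\end{prop}
\begin{proof}
The semistable vortices lie over an open substack $\cB_{\leq\delta}$ that depends only on $S$. For $\chi$ large, $A=R\Gamma(U^\vee\otimes F)$ is a vector bundle there, and $e\circ b$ is a quadratic form on $A$. Our category is the quotient of $\MF(A)$ by the objects supported on unstable vortices, up to summands.

Suppose that $D$ is an isotropic subbundle of a quadratic bundle $A'$, and that $A'\to D^\vee(1)$ is surjective. Pulling back to $D^\perp$ and pushing forward gives a functor $\MF(D^\perp/D)\to\MF(A')$ that preserves supports. It is an equivalence, because locally on the base it is Kn\"orrer periodicity \cite{Hi}.

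Take two presentations, with Lagrangians $I_1,I_2\subset S$ and quadratic bundles $A_1,A_2$. Let $A_{12}=R\Gamma(F\otimes\cone(I_1\oplus I_2\to S))$. Its elements are represented by Dolbeault triples $(s,\alpha_1,\alpha_2)$ with $\bar\partial s=\alpha_1+\alpha_2$, and it has the quadratic form $\frac12\int\langle s,\alpha_1-\alpha_2\rangle$. This restricts to the given form on $A_1=\{\alpha_2=0\}$, and to minus the given form on $A_2=\{\alpha_1=0\}$. Pairing with $A_2$ gives the exact sequence
\[
0\to A_1\to A_{12}\to H^1(F\otimes I_2)=A_2^\vee(1)\to0,
\]
and similarly for $A_1$. So $A_{12}$ is a nondegenerate quadratic bundle, and $A_1=A_2^\perp$. The reduction of $A_2\oplus A_{12}$ by the diagonal copy of $A_2$ is $A_1$.

It remains to find a Lagrangian subbundle of $A_{12}$, for then $A_2\oplus A_{12}$ also reduces to $A_2$. The reduction of $A_{12}$ by $H^1(F\otimes(I_1\cap I_2))$ is $H^0(F\otimes T)$, where $T$ is the torsion of $S/(I_1+I_2)$. Its form is induced by residues from the pairing $\langle x_1-x_2,y\rangle$ on $T$, where $x=x_1+x_2$ with $x_i$ a rational section of $I_i$. This pairing is alternating and nondegenerate, so $T$ has a Lagrangian subsheaf.
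\end{proof}

\begin{proof}[Proof of Corollary \ref{C:covers}]
Apply Theorem \ref{T:triality} to $S^+$ and $S^-$. Because $w_2(P)\neq0$, both $\deg\xi$ and $\deg\xi^\sharp$ are odd. Let $S$ be either bundle.

We claim that every semistable vortex has $Q=0$. If $Q$ has rank $2$, then $\wedge^2Q$ is a nonzero nilpotent Higgs field on $P$. If $Q$ has rank $1$, then its image saturates to an isotropic line subbundle $\ell\subset S$ of degree greater than $-\frac12\deg\xi$. Riemann--Roch then gives a nonzero section of $\Hom(\ell^\perp/\ell,\ell\otimes K)$, which is again a nilpotent Higgs field. Both are excluded.

So the critical locus is the zero section of the quadratic bundle $A=H^0(U^\vee\otimes F)$ over $N$. In particular the form is generically nondegenerate. Its radical at $F$ is $H^0(F\otimes S)$, so for $\chi$ large it is nonzero on every fiber. By Koszul duality for quadrics \cite{Ku1,BDFIK}, the graded matrix factorizations supported on the zero section are then the perfect modules over the even Clifford algebra of $A$.

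The rank $\chi$ of $A$ is even, and $\det A\,(-\chi/2)\cong K_N$. So the center of this algebra is the structure sheaf of the double cover branched along the discriminant, which lies in $|-2K_N|$. The algebra is Azumaya over its center where the corank is at most $1$ \cite[\S3.5]{Ku1}.
\end{proof}

\end{document}
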